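\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The same theory, Elliott invariant and Cuntz semigroup]{Simple nuclear \cstar-algebras with the same theory, Elliott invariant and Cuntz semigroup}
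\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L35, 46L05, 46L80, 03C66, 03E15}
\keywords{Continuous logic, nuclear \cstar-algebras, Cuntz semigroup, opposite algebra}

\begin{abstract}
We construct $2^{\aleph_0}$ simple, separable, unital, monotracial AH algebras which are elementarily equivalent and have the same Elliott invariant and the same Cuntz semigroup, but no two of which are stably isomorphic. This answers a question of Farah, Hart, Lupini, Robert, Tikuisis, Vignati and Winter. The theory can be replaced by any smooth invariant. Each of our algebras is elementarily equivalent to its opposite without being stably isomorphic to it. In particular, there is a simple, separable, nuclear \cstar-algebra which is not isomorphic to its opposite.
\end{abstract}

\maketitle

\section{Introduction}

The Elliott programme asks to what extent a simple, separable, nuclear \cstar-algebra $A$ is determined by $\Ell(A)$, the invariant consisting of its ordered $K$-theory, the class of its unit, its traces, and their pairing with $K_0$. Examples of R\o rdam (\cite{Ror}) and Toms (\cite{Toms}) showed that $\Ell(A)$ does not suffice in general. In \cite{FHL}, Farah, Hart, Lupini, Robert, Tikuisis, Vignati and Winter proved that the features separating the known counterexamples are recorded in the first-order theory $\Th(A)$. This led them to the following.

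\begin{question}[{\cite[Question 1]{FHL}}]\label{Q.main}
Is a simple, separable, unital, nuclear \cstar-algebra $A$ determined up to isomorphism by $\Th(A)$ and $\Ell(A)$?
\end{question}

They expected a negative answer, to be obtained from some new construction. The counterexamples given in \cite[\S 3.12]{FHL}, due to Phillips, are elementary submodels of the Calkin algebra and are not nuclear; even the exact case was left open there. We show that the answer is negative, and that it stays negative if the Cuntz semigroup is added to the invariant.

\begin{theorem}\label{T.main}
There is a family of $2^{\aleph_0}$ simple, separable, unital, monotracial AH algebras with the following properties.
\begin{enumerate}
\item They are elementarily equivalent to each other and to their opposites.
\item They have the same Elliott invariant, and their Cuntz semigroups are isomorphic by maps preserving the class of the unit.
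\item No two of them are stably isomorphic, and none is stably isomorphic to its opposite.
\end{enumerate}
Given any smooth invariant $\Phi$, the family can be chosen so that in addition $\Phi$ is constant on these algebras and their opposites.
\end{theorem}

The cardinality is the largest possible. By a \emph{smooth invariant} we mean a Borel map, constant on isomorphism classes, from the standard Borel space of separable \cstar-algebras (\cite{Kec}) into a standard Borel space. We place the theorem in three contexts.

\smallskip
\paragraph{\bf The theory as an invariant.}
The theory is a smooth invariant (\cite[Proposition 5.1]{FTT}). So is membership in each of countably many classes definable by uniform families of formulas (\cite[\S 5.7 and \S 5.17]{FHL}), and therefore no countable list of such properties can repair Question~\ref{Q.main}. Smoothness of the theory was used in \cite{CCF} to find elementarily equivalent, nonisomorphic AF algebras, and we borrow that idea. Those algebras are of course distinguished by $K_0$.

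\smallskip
\paragraph{\bf The Cuntz semigroup.}
The algebras of \cite{Toms} are distinguished by their Cuntz semigroups. The closest earlier result that we know of is due to Hirshberg and Phillips (\cite{HP}), who found uncountably many simple AH algebras with the same Elliott invariant and the same radius of comparison. These are told apart by the radii of comparison of corners, and so again by the Cuntz semigroup.

\smallskip
\paragraph{\bf Opposite algebras.}
Building on Connes' factors not isomorphic to their opposites (\cite{Con}), Phillips (\cite{Phi}) obtained simple separable \cstar-algebras with this property, and Phillips and Viola (\cite{PV}) obtained exact ones. There are nonsimple nuclear examples (\cite{PhiCT}) and equivariant examples (\cite{DHP}). Farah and Hirshberg (\cite{FH}) used Jensen's diamond to construct a simple, nuclear, nonseparable example, and recorded the separable case as open. Theorem~\ref{T.main} settles that case.

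\smallskip
\paragraph{\bf The method.}
Our connecting maps are of Villadsen's second type (\cite{Vil}): point evaluations are twisted by line bundles on large projective spaces, so that a Chern class obstruction survives in the limit. For recent uses of this device see \cite{ELN} and \cite{TomsK1}. Joining several systems by point evaluations is an idea of Hirshberg and Phillips (see \cite{HP}), and the rigid groups in \S\ref{S.groups} go back to Pontryagin (see \cite[\S 88]{Fuc}).

The new ingredient is Proposition~\ref{P.obstruction}. It shows that projections in $\mathrm C(\bbT^2)\otimes A\otimes\cK$ retain part of the cup product $H^1\times H^1\to H^2$ of a space used in building $A$. Roughly, if an isomorphism acts on $H^1$ as a scalar then it acts on $H^2$ as the square of that scalar. Passing to the opposite algebra requires the action on $H^2$ to be $-1$ modulo $3$, and $-1$ is not a square modulo $3$. We plant infinitely many independent copies of this obstruction in one algebra, and a zero--one law takes care of the theory.

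\section{The construction}\label{S.construction}

Vector bundles are complex and hermitian, $\theta$ is the trivial line bundle, and cohomology is \v Cech cohomology. If $E$ is a bundle of constant positive rank on a compact metric space $Y$, then $\End(E)$ is the \cstar-algebra of its continuous endomorphisms. We identify $K_*(\End(E))$ with $K^*(Y)$ and $\Cu(\End(E))$ with $\Cu(\mathrm C(Y))$. All our spaces are finite disjoint unions of inverse limits of products of tori and complex projective spaces. Their $K$-theory is therefore torsion-free, the K\"unneth formula holds, and the Chern character is injective.

We write $\bbZ_2$ for the $2$-adic integers, $\bbZ_{(3)}$ for the ring of rationals with denominator prime to $3$, and $\bbN=\{1,2,\dots\}$. Fix distinct primes $\ell_i\geq5$, for $i\in\bbN$, and let $D_i:=\bbZ[1/\ell_i]$.

\subsection{Groups of rank two}\label{S.groups}
For $x\in\bbZ_2$ let
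\[
\Gamma_i(x):=\{(s,t)\in\bbZ[1/(2\ell_i)]^2 : t-xs\in\bbZ_2\}.
\]
This group contains $u_1:=(1,0)$ and $u_2:=(0,1)$. Let $b:=u_1\wedge u_2$.

\begin{lemma}\label{L.groups}
Let $\Gamma:=\Gamma_i(x)$, and let $x^{(k)}$ be an integer congruent to $x$ modulo~$2^k$.
\begin{enumerate}
\item $\Gamma$ is the increasing union of the free $D_i$-modules $\Gamma^{(k)}$ with basis $2^{-k}(1,x^{(k)})$, $u_2$. Also $\bigwedge^2\Gamma=\bbZ[1/(2\ell_i)]\,b$, $\ \Gamma/3^n\Gamma\cong(\bbZ/3^n)^2$ and $\bigcap_n3^n\Gamma=0$.
\item For $m\in\bbZ$ there is an isomorphism $\Gamma\to\Gamma_i(x+m)$ sending $b$ to $b$. There is an isomorphism $\Gamma\to\Gamma_i(-x)$ sending $b$ to $-b$.
\item If $x$ is transcendental over $\bbQ$, then every endomorphism of $\Gamma$ is multiplication by an element of $D_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\bbZ[1/(2\ell_i)]\cap\bbZ_2=D_i$, the module $\Gamma^{(k)}$ consists exactly of those $(s,t)\in\Gamma$ with $s\in2^{-k}D_i$. This gives the first two assertions. The other two follow from $\bbZ^2\subseteq\Gamma\subseteq\bbZ[1/(2\ell_i)]^2$.

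(2) Use $(s,t)\mapsto(s,t+ms)$ and $(s,t)\mapsto(s,-t)$.

(3) An endomorphism has the form $(s,t)\mapsto(ps+qt,p's+q't)$ with rational coefficients. Applying it to $2^{-k}(1,x^{(k)})$ we get
\[
p'+q'x^{(k)}-x(p+qx^{(k)})\in2^k\bbZ_2 .
\]
In the limit $p'+q'x-px-qx^2=0$, so $q=p'=0$ and $p=q'$. Finally $pu_2\in\Gamma$ implies $p\in D_i$.
\end{proof}

The dual group $X$ of $\Gamma$ is an inverse limit of $2$-tori, so
\[
K^1(X)=H^1(X)=\Gamma,\qquad K^0(X)=\bbZ\oplus H^2(X)=\bbZ\oplus\textstyle\bigwedge^2\Gamma .
\]
Let $H$ be the line bundle on $X$ with $c_1(H)=b$, pulled back from the dual of~$\bbZ^2$. Its class is $1+b$. By Lemma~\ref{L.groups}, the subgroups $X[3^n]$ of points killed by $3^n$ have $9^n$ elements, and their increasing union is dense in $X$.

\subsection{Projective spaces}\label{S.projective}
Let $\mathbf P_i(N)$ be the inverse limit of copies of $\mathbb{CP}^N$ under the map which raises every homogeneous coordinate to the power $\ell_i$. Let $L$ be the pullback of the tautological line bundle from the first copy, and let $y:=c_1(L)$. On $\widetilde K^0(\mathbb{CP}^N)$ the bonding map is triangular in the basis $(L-1)^k$, $1\leq k\leq N$, with diagonal entries $\ell_i^k$. Therefore
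\[
\widetilde K^0(\mathbf P_i(N))=\bigoplus_{k=1}^ND_i\,(L-1)^k,\qquad H^*(\mathbf P_i(N);\bbQ)=\bbQ[y]/(y^{N+1}),
\]
and $K^1(\mathbf P_i(N))=0$. Complex conjugation induces an involution $\chi$ of $\mathbf P_i(N)$. It fixes the base point $[1:0:\dots:0]$, and $\chi^*\overline L\cong L$.

\subsection{The algebras}
Fix $x=(x_i)\in\bbZ_2^{\bbN}$ and $\sigma=(\sigma_i)\in\{\pm1\}^{\bbN}$, and let $X_i$ be the dual of $\Gamma_i:=\Gamma_i(x_i)$. We recursively choose integers $d_n$, $r_n$, $N_n$ and finite sets $V_n^i$. None of these choices depends on $x$ or $\sigma$. Start with $r_0:=1$, $d_0:=3$ and $r_1:=3$.

Suppose $r_n$ and $N_1,\dots,N_{n-1}$ have been chosen. For $1\leq i\leq n$ let
\[
Z_n^i:=\prod_{j=i}^{n-1}\mathbf P_i(N_j),\qquad Y_n^i:=X_i\times Z_n^i,\qquad Y_n:=\bigsqcup_{i=1}^nY_n^i ,
\]
where $Z_n^n$ is a point, and fix a metric on each $Z_n^i$. We call $Y_n^i$ the $i$-th \emph{column} of $Y_n$. The involution $\chi$ acts on it through the factor $Z_n^i$. Let $o_n\in Y_n^1$ be the point whose coordinates are the identity of $X_1$ and the base points.

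Choose a finite $\chi$-invariant set $V_n^i\subseteq Z_n^i$ whose projection to $Z_m^i$ is $1/n$-dense whenever $i\leq m\leq n$. Let $W_n$ be the list of all points of $\bigsqcup_{i\leq n}X_i[3^n]\times V_n^i$, followed by enough repetitions of $o_n$ to make $d_n:=|W_n|+1$ a power of $3$. Put
\[
r_{n+1}:=d_nr_n,\qquad N_n:=4^nr_{n+1}.
\]

We define a map $\pi_n\colon Y_{n+1}\to Y_n$ and line bundles $L_n$, $M_n$ on $Y_{n+1}$ as follows.
\begin{itemize}
\item On a column $i\leq n$, the map $\pi_n$ is the projection onto $Y_n^i$, the bundle $L_n$ is the bundle $L$ of the factor $\mathbf P_i(N_n)$, and $M_n$ is trivial.
\item On the new column $Y_{n+1}^{n+1}=X_{n+1}$, the map $\pi_n$ is constant with value $o_n$, the bundle $L_n$ is trivial, and $M_n:=H^{\sigma_{n+1}}$.
\end{itemize}
Bundles $E_n$ of rank $r_n$ on $Y_n$ are given by $E_1:=H^{\sigma_1}\oplus\theta\oplus\theta$ and
\begin{equation}\label{Eq.E}
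E_{n+1}:=(\pi_n^*E_n\otimes M_n)\oplus\bigoplus_{w\in W_n}\big((E_n)_w\otimes L_n\big).
\end{equation}
Let $A_n:=\End(E_n)$ and define unital embeddings $\varphi_n\colon A_n\to A_{n+1}$ by
\[
\varphi_n(f):=(\pi_n^*f\otimes1)\oplus\bigoplus_{w\in W_n}(f(w)\otimes1).
\]
The inductive limit is denoted $A(x,\sigma)$. It is a separable, unital AH algebra, and in particular it is nuclear. We write $A(x)$ when all $\sigma_i$ are $1$.

On $K^0$, and also on the Cuntz semigroup, $\varphi_n$ induces the map
\begin{equation}\label{Eq.map}
\xi\mapsto\pi_n^*\xi\otimes M_n+\rho_n(\xi)[L_n],\qquad\text{where }\rho_n(\xi):=\sum_{w\in W_n}\rank_w\xi .
\end{equation}
On $K^1$ it induces $\pi_n^*$, which is zero on the new column.

\begin{lemma}\label{L.simple}
The algebra $A(x,\sigma)$ is simple and monotracial.
\end{lemma}

\begin{proof}
A nonzero $f\in A_m$ is nonzero at every point of some open box in some $X_i\times Z_m^i$. For large $n$, a point $w\in W_n\cap Y_n^i$ projects into this box, so the image of $f$ in $A_n$ is nonzero at $w$. Its image in $A_{n+1}$ then vanishes nowhere and is full. This proves simplicity.

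Tracial states of $A_n$ correspond to probability measures on $Y_n$, and $\varphi_n$ induces the map
\begin{equation}\label{Eq.trace}
\mu\mapsto\frac1{d_n}\Big((\pi_n)_*\mu+\sum_{w\in W_n}\delta_w\Big).
\end{equation}
This contracts total variation distances by the factor $1/d_n\leq1/3$. The inverse limit of the trace spaces is therefore a single point.
\end{proof}

\subsection{Symmetries}
Write $\sigma x:=(\sigma_ix_i)$, and write $\sigma=^*\sigma'$ if $\sigma_i=\sigma'_i$ for all but finitely many $i$.

\begin{proposition}\label{P.symmetries}
The following hold for all $x$, $\sigma$ and $\sigma'$.
\begin{enumerate}
\item $A(x,\sigma)\cong A(\sigma x)$, and $A(x)\cong A(x+m)$ for all $m\in\bbZ^{\bbN}$.
\item $A(x,\sigma)^{\op}\cong A(x,-\sigma)$.
\item $A(x,\sigma)$ and $A(x,\sigma')$ have the same Elliott invariant, and their Cuntz semigroups are isomorphic by a map preserving the class of the unit.
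\item If $\sigma=^*\sigma'$ then $A(x,\sigma)$ and $A(x,\sigma')$ are stably isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An isomorphism of discrete groups induces an isomorphism of their duals, which preserves the identity and the sets $X[3^n]$. A line bundle is determined by its first Chern class. Hence the inductive system depends, up to isomorphism, only on the isomorphism types of the pairs $(\Gamma_i,\sigma_ib)$. Now apply Lemma~\ref{L.groups} (2).

(2) Transposition is an isomorphism $\End(E)^{\op}\to\End(\overline E)$ compatible with sums, tensor products and pullbacks. So $A(x,\sigma)^{\op}$ is the limit of the system built from $\overline{E_1}$, $\overline{M_n}$ and $\overline{L_n}$. Pulling back by $\chi$ restores each $L_n$, permutes each $W_n$, and leaves $H^{-\sigma_i}$ in the place of $H^{\sigma_i}$.

(3) The two systems have the same spaces $Y_n$. Consider the map of $\mathrm C(Y_n,\cK)$ which is the identity on the columns with $\sigma_i=\sigma_i'$ and is $a\mapsto\overline a\circ\chi$ on the others, where the bar is entrywise conjugation. It is a real-linear $^*$-automorphism. It therefore induces automorphisms of $\Cu(\mathrm C(Y_n))$ and of the ordered group $K^0(Y_n)$, both of which we denote by $\gamma_n$.

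The list $W_n$ is $\chi$-invariant in each column and $\chi$ fixes $o_n$. So $\gamma_n$ preserves $\rho_n$ and the rank at $o_n$. On the columns $i\leq n$ we have $\gamma_{n+1}\pi_n^*=\pi_n^*\gamma_n$ and $\gamma_{n+1}[L_n]=[L_n]$. On the new column \eqref{Eq.map} reads
\[
\xi\mapsto(\rank_{o_n}\xi)[H^{\sigma_{n+1}}]+\rho_n(\xi)[\theta],
\]
and $\gamma_{n+1}$ sends $[H^{\sigma_{n+1}}]$ to $[H^{\sigma'_{n+1}}]$. Thus the $\gamma_n$ intertwine the maps \eqref{Eq.map} of the two systems. They match the classes of the units at the first stage, and hence at every stage.

Ordered $K_0$ and $\Cu$ (\cite{CEI}) are continuous under inductive limits, so we obtain isomorphisms of both. The maps on $K^1$ and the maps \eqref{Eq.trace} do not depend on $\sigma$. Finally, $\gamma_n$ preserves the rank of a $K^0$-class on each column, and hence its pairing with traces.

(4) Suppose $\sigma_i=\sigma_i'$ for $i>n$, and let $E_n$, $E_n'$ be the two bundles at stage $n$. From this stage on the recursions \eqref{Eq.E} coincide. Continuing the recursion from $E_n\oplus E_n'$ gives a separable algebra which has both algebras as full corners. They are stably isomorphic by \cite{Bro}.
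\end{proof}

\section{$K$-theory}\label{S.K}

Let $A:=A(x,\sigma)$, and let $K^0(Z^i)$ be the increasing union of the rings $K^0(Z_n^i)$. By \eqref{Eq.map}, a class of rank zero supported on column $i$ is simply pulled back to column $i$ of the next stage, and it is zero on the other columns. We thus have subgroups
\[
J_i:=\textstyle\bigwedge^2\Gamma_i\otimes K^0(Z^i)\ \subseteq\ I_i:=\bigcup_n\widetilde K^0(Y_n^i)\ \subseteq\ K_0(A)
\]
(injectivity is checked below). Similarly $K_1(A)=\bigoplus_i\Gamma_i\otimes K^0(Z^i)$. Let $b_i:=b\otimes1\in J_i$. The purpose of the primes $\ell_i$ is to make these subgroups recognizable. Call an element of a group \emph{$k^\infty$-divisible} if it is divisible by every power of $k$.

\begin{lemma}\label{L.divisible}
The maps $K^0(Y_n)\to K_0(A)$ are injective. The set of $\ell_i^\infty$-divisible elements of $K_0(A)$ is $I_i$, and the set of $(2\ell_i)^\infty$-divisible elements is $J_i$. The set of $\ell_i^\infty$-divisible elements of $K_1(A)$ is $\Gamma_i\otimes K^0(Z^i)$.
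\end{lemma}

\begin{proof}
Let $\iota\colon Y_n\to Y_{n+1}$ be the section of $\pi_n$ which appends the base point in each column. Then $\iota^*(\varphi_n)_*\xi=\xi+\rho_n(\xi)[\theta]$. After inverting $3$ this map has the inverse $\xi\mapsto\xi-d_n^{-1}\rho_n(\xi)[\theta]$. So every connecting map has a left inverse after inverting $3$, and $K^0(Y_n)[1/3]$ is a direct summand of $K_0(A)[1/3]$. Since $K^0(Y_n)$ is torsion-free, injectivity follows.

It also follows that a class in $K^0(Y_n)$ which is $k^\infty$-divisible in $K_0(A)$ is $k^\infty$-divisible in $K^0(Y_n)[1/3]$. The latter group is the direct sum, over $j\leq n$, of the groups
\[
\bbZ[1/3],\qquad\widetilde K^0(Z_n^j)[1/3],\qquad\big(\textstyle\bigwedge^2\Gamma_j\otimes K^0(Z_n^j)\big)[1/3].
\]
These are free modules over $\bbZ[1/3]$, $\bbZ[1/(3\ell_j)]$ and $\bbZ[1/(6\ell_j)]$, respectively. So the divisible elements lie in $I_i$ and $J_i$ as claimed. Conversely, $I_i$ is a $D_i$-module and $J_i$ is a $\bbZ[1/(2\ell_i)]$-module.

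For $K_1$, note that $\Gamma_j\otimes K^0(Z^j)$ is a $D_j$-module contained in a free $\bbZ[1/(2\ell_j)]$-module.
\end{proof}

Let $\Theta_i\in K_0(A)$ be the class of the trivial line bundle on the whole of $Y_i$. By \eqref{Eq.map}, at a stage $n\geq i$ it has constant rank $r_n/r_i$, and its restriction to the column $Y_n^i$ is
\begin{equation}\label{Eq.F}
F_n^i:=[\theta]+\sum_{j=i}^{n-1}m_j[L_j],\qquad m_j:=(d_j-1)\frac{r_j}{r_i}.
\end{equation}
This class does not depend on $\sigma$. Since $m_j\leq r_{j+1}$, we have
\begin{equation}\label{Eq.small}
\sum_{j=i}^{n-1}\frac{m_j}{N_j+1}\leq\sum_{j\geq1}4^{-j}<\frac12 .
\end{equation}
The bundle $E_i$ has rank $r_i$ everywhere, and by \eqref{Eq.E} its class on the column $Y_i^i$ is $r_i+r_{i-1}\sigma_ib$. Therefore for every $i$
\begin{equation}\label{Eq.unit}
[1_A]\in r_i\Theta_i+r_{i-1}\sigma_ib_i+(I_1+\dots+I_{i-1}).
\end{equation}

\section{The obstruction}\label{S.obstruction}

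In this section we fix one column $X\times Z$, where $X$ is the dual of $\Gamma=\Gamma_i$ and $Z=Z_n^i$. Let $F:=F_n^i$, $y_j:=c_1(L_j)$, and
\[
R:=K^0(Z)\otimes\bbZ_{(3)},\qquad\cO:=\bbZ_{(3)}[y_i,\dots,y_{n-1}]/(y_j^{N_j+1})_j\subseteq H^*(Z;\bbQ).
\]
Let $a_1,a_2$ be a basis of $H^1(\bbT^2)$ and put
\[
\omega:=a_1u_1+a_2u_2\in H^2(\bbT^2\times X).
\]
Then $\omega^2/2=-a_1a_2b$ and $b^2=b\omega=\omega^3=0$. The classes $1$, $b$, $\omega$, $\omega^2/2$ are linearly independent over $\bbQ$. We identify $K^0(\bbT^2\times X)$ with the even integral cohomology by the Chern character. The line bundle with first Chern class $\omega$ then has class $1+\omega+\omega^2/2$, where
\begin{equation}\label{Eq.omega}
\omega\in K^1(\bbT^2)\otimes\Gamma,\qquad\omega^2/2\in\widetilde K^0(\bbT^2)\otimes\bbZ b .
\end{equation}

\begin{proposition}\label{P.obstruction}
Suppose $\eta,\kappa,\nu\in R$ are such that each of
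\[
F+b\eta,\qquad F+b\eta+b\nu,\qquad F+b\eta+\omega\kappa+\tfrac{\omega^2}2\nu
\]
is the class of a vector bundle in $K^0(\bbT^2\times X\times Z)\otimes\bbQ$. Then $\nu\notin-1+3R$.
\end{proposition}

\begin{proof}
For a class $\xi$ of rank $r$ consider the Laurent polynomial
\[
P_\xi(t):=t^r\exp\Big(\sum_{k\geq1}(-1)^{k-1}(k-1)!\,\ch_k(\xi)\,t^{-k}\Big)
\]
with coefficients in even rational cohomology. We have $P_{\xi+\xi'}=P_\xi P_{\xi'}$. If $\xi$ is the class of a vector bundle, then $P_\xi=\sum_{k=0}^rc_k(\xi)t^{r-k}$ by the splitting principle, so $P_\xi$ is a polynomial. In particular
\[
P:=P_F=t\prod_j(t+y_j)^{m_j},\qquad P(0)=0,\qquad P'(0)=e:=\prod_jy_j^{m_j}.
\]

For $\zeta\in R$ let
\[
G_\zeta(t):=\sum_{k\geq0}(-1)^kk!\,\ch_k(\zeta)\,t^{-k-1}.
\]
If $\zeta$ is a line bundle then $G_\zeta=(t+c_1(\zeta))^{-1}$. Since $R$ is spanned over $\bbZ_{(3)}$ by tensor products of the $L_j$, we have $G_\zeta\in\cO[t^{-1}]$ for all $\zeta\in R$. Comparing coefficients shows that
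\[
P_{h\zeta}=\exp(hG_\zeta)\ \text{ for }h\in H^2(\bbT^2\times X),\qquad
P_{h\zeta}=\exp(hG_\zeta')\ \text{ for }h\in H^4(\bbT^2\times X),
\]
where the prime denotes the derivative in $t$.

By the hypothesis, the following three expressions are polynomials:
\begin{gather*}
P\cdot(1+bG_\eta),\qquad P\cdot(1+bG_\eta+bG_\nu),\\
P\cdot\big(1+bG_\eta+\omega G_\kappa+\tfrac{\omega^2}2(G_\kappa^2+G_\nu')\big).
\end{gather*}
Subtract the first from the second, and read off the coefficients of $\omega$ and $\omega^2/2$ in the third. We find that
\[
S:=PG_\nu,\qquad Q:=PG_\kappa,\qquad U:=P\cdot(G_\kappa^2+G_\nu')
\]
all belong to $\cO[t]$. Since $P^2G_\nu'=S'P-SP'$, we have $PU=Q^2+S'P-SP'$. Evaluating at $t=0$ gives
\begin{equation}\label{Eq.square}
Q(0)^2=S(0)\,e\qquad\text{in }\cO .
\end{equation}

Now assume $\nu=-1+3\nu_0$ with $\nu_0\in R$. Then $S=-P/t+3PG_{\nu_0}$, and comparing constant coefficients gives $S(0)\in-e+3\cO$. By \eqref{Eq.square}, $-e^2$ is a square in $\cO/3\cO$.

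Let $N:=\prod_j(N_j+1)$. The substitution $y_j\mapsto s^{N/(N_j+1)}$ defines a ring homomorphism $\cO/3\cO\to\bbF_3[s]/(s^N)$. It sends $e$ to $s^k$, where
\[
k=N\sum_j\frac{m_j}{N_j+1}<\frac N2
\]
by \eqref{Eq.small}. So $-s^{2k}$ is a nonzero square in $\bbF_3[s]/(s^N)$. The lowest nonzero coefficient of a square root of it is then a square root of $-1$ in $\bbF_3$, a contradiction.
\end{proof}

\section{Non-isomorphism}\label{S.noniso}

\begin{theorem}\label{T.rigid}
Suppose every $x_i$ is transcendental over $\bbQ$. Then
\begin{enumerate}
\item $A(x,\sigma)$ and $A(x,\sigma')$ are isomorphic if and only if $\sigma=\sigma'$;
\item they are stably isomorphic if and only if $\sigma=^*\sigma'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{P.symmetries} (4), only the direct implications need a proof. Let $A:=A(x,\sigma)$ and $B:=A(x,\sigma')$, let $\psi\colon A\otimes\cK\to B\otimes\cK$ be an isomorphism, and let $\alpha:=\psi_*$. We use the notation of \S\ref{S.K} for both algebras. By Lemma~\ref{L.divisible}, $\alpha$ maps each of the groups $I_i$, $J_i$ and $\Gamma_i\otimes K^0(Z^i)$ onto its counterpart for $B$.

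\smallskip
\emph{Step 1: the image of the unit.}
Represent $\alpha[1_A]$ by $\xi\in K^0(Y_{n_0})$. By \eqref{Eq.map}, the differences between the ranks of $\xi$ on the columns $1,\dots,n_0$ do not change at later stages. By \eqref{Eq.unit} we have $\alpha[1_A]\in r_iK_0(B)+\sum_kI_k$ for every $i$, so these differences are divisible by every $r_i$. Hence $\xi$ has constant rank. Write this rank as $\lambda r_{n_0}$, with $\lambda\in\bbZ[1/3]$ positive. Then
\begin{equation}\label{Eq.lambda}
\alpha[1_A]-\lambda[1_B]\in(I_1+\dots+I_{n_0})\otimes\bbQ .
\end{equation}
Applying $\alpha^{-1}$ shows that the corresponding constant for $\psi^{-1}$ is $1/\lambda$. If $\psi$ comes from an isomorphism $A\to B$, then \eqref{Eq.lambda} holds with $\lambda=1$ and $n_0=0$. It therefore suffices to prove $\sigma_i=\sigma_i'$ for every $i>n_0$. Fix such an $i$.

\smallskip
\emph{Step 2: the action on column $i$.}
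The module $D_i\otimes K^0(Z^i)$ is free over $D_i$, so $\Gamma_i\otimes K^0(Z^i)$ is a direct sum of copies of $\Gamma_i$. The restriction of $\alpha$ to $\Gamma_i\otimes1$ has only finitely many nonzero components, because $\Gamma_i$ is torsion-free of finite rank. By Lemma~\ref{L.groups} (3), each component is a scalar. Hence there is $\kappa\in D_i\otimes K^0(Z^i)$ such that
\begin{equation}\label{Eq.kappa}
\alpha(u\otimes1)=u\kappa\qquad\text{for all }u\in\Gamma_i .
\end{equation}
Since $\alpha(b_i)\in J_i$, there is $\nu\in\bbZ[1/(2\ell_i)]\otimes K^0(Z^i)$ such that $\alpha(b_i)=b\nu$.

Let $n>i$ be large enough that all the classes in this step are defined at stage $n$, and write $F:=F_n^i$. The restriction of $\alpha(\Theta_i)$ to $Y_n^i$ has the form $F_0+b\eta$, with $F_0\in K^0(Z_n^i)$ and $\eta\in\bbZ[1/(2\ell_i)]\otimes K^0(Z_n^i)$. Elements of $I_k$ with $k\neq i$ restrict to zero on $Y_n^i$. So \eqref{Eq.lambda}, together with \eqref{Eq.unit} for $A$ and for $B$, gives
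\[
r_i(F_0+b\eta)+r_{i-1}\sigma_ib\nu=\lambda(r_iF+r_{i-1}\sigma_i'b).
\]
Equivalently,
\begin{equation}\label{Eq.compare}
F_0=\lambda F\qquad\text{and}\qquad d_{i-1}\eta+\sigma_i\nu=\lambda\sigma_i' .
\end{equation}

Restrict the first equation to the factor $\mathbf P_i(N_i)$. By \eqref{Eq.F} the coefficient of $L_i-1$ is $\lambda(d_i-1)$, and it must belong to $D_i$. As $\lambda\in\bbZ[1/3]$ and $d_i-1$ is prime to $3$, it follows that $\lambda$ is an integer. The same argument for $\psi^{-1}$ shows that $1/\lambda$ is an integer, so $\lambda=1$. Since $3$ divides $d_{i-1}$, \eqref{Eq.compare} now says that
\begin{equation}\label{Eq.congruence}
F_0=F\qquad\text{and}\qquad\nu\in\sigma_i\sigma_i'+3R ,
\end{equation}
where $R=K^0(Z_n^i)\otimes\bbZ_{(3)}$. The elements $\eta$, $\kappa$ and $\nu$ all lie in $R$, and \eqref{Eq.congruence} persists when $n$ is increased.

\smallskip
\emph{Step 3: positivity.}
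The K\"unneth isomorphism
\[
K_0(\mathrm C(\bbT^2)\otimes A)\cong\big(K^0(\bbT^2)\otimes K_0(A)\big)\oplus\big(K^1(\bbT^2)\otimes K_1(A)\big)
\]
is natural in $A$. Under it, $\id\otimes\psi$ induces $\id\otimes\alpha$, which therefore sends classes of projections to classes of projections.

Consider the three line bundles on $\bbT^2\times Y_i$ which are trivial on the columns $k<i$ and whose first Chern classes on $\bbT^2\times Y_i^i=\bbT^2\times X_i$ are $0$, $b$ and $\omega$. Their classes in $K_0(\mathrm C(\bbT^2)\otimes A)$ are
\[
\Theta_i,\qquad\Theta_i+b_i,\qquad\Theta_i+\omega+\omega^2/2 .
\]
Their images under $\id\otimes\alpha$ are classes of projections in $\mathrm C(\bbT^2)\otimes B\otimes\cK$. After increasing $n$, these images are represented by vector bundles on $\bbT^2\times Y_n$. By \eqref{Eq.omega}, \eqref{Eq.kappa} and \eqref{Eq.congruence}, the restrictions of these bundles to $\bbT^2\times Y_n^i$ have the classes
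\[
F+b\eta,\qquad F+b\eta+b\nu,\qquad F+b\eta+\omega\kappa+\tfrac{\omega^2}2\nu .
\]
Proposition~\ref{P.obstruction} gives $\nu\notin-1+3R$. By \eqref{Eq.congruence}, $\sigma_i\sigma_i'=1$.
\end{proof}

Together with Proposition~\ref{P.symmetries} (2), this yields explicit examples.

\begin{corollary}\label{C.opposite}
If every $x_i$ is transcendental, then the simple, separable, unital, nuclear \cstar-algebra $A(x,\sigma)$ is not stably isomorphic to its opposite.\qed
\end{corollary}

\begin{remark}
The algebras $\mathrm C(\bbT^2)\otimes A$ and $\mathrm C(\bbT^2)\otimes A^{\op}$ are opposite to each other and have isomorphic ordered $K_0$-groups. This does not conflict with Step~3. The canonical isomorphism between these groups reverses the sign of the Bott element of $\bbT^2$, and Step 3 uses that $\id\otimes\psi$ acts trivially on $K^*(\bbT^2)$.
\end{remark}

\section{Elementary equivalence}\label{S.ee}

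Fix a separable Hilbert space $\mathcal H$. In the standard Borel space of \cite{Kec}, a sequence in $B(\mathcal H)$ is a code for the \cstar-algebra that it generates.

\begin{lemma}\label{L.Borel}
There is a Borel map which assigns to each $x\in\bbZ_2^{\bbN}$ a code for $A(x)$.
\end{lemma}

\begin{proof}
Carry out the construction of \S\ref{S.construction} with $\bbZ[1/(2\ell_i)]^2$ in place of $\Gamma_i(x_i)$ and with all $\sigma_i=1$. Call the resulting separable algebra $C$, and represent it faithfully on $\mathcal H$. The inclusion $\Gamma_i(x_i)\subseteq\bbZ[1/(2\ell_i)]^2$ induces a surjection of the dual groups. This surjection is bijective on the points killed by $3^n$, and it is compatible with the bundles $H$, which are pulled back from the dual of $\bbZ^2$. Pullback therefore identifies every $A(x)$ with a subalgebra of $C$.

Let $C_n(x)\subseteq A(x)$ be the algebra obtained at stage $n$ by using the subgroups $\Gamma_i(x_i)^{(n)}$ of Lemma~\ref{L.groups} in place of $\Gamma_i(x_i)$. These algebras increase with $n$, and their union is dense in $A(x)$. Moreover $C_n(x)$ depends only on the residues of $x_1,\dots,x_n$ modulo $2^n$. Choose a dense sequence in each of the countably many subalgebras of $C$ which arise in this way. We obtain countably many locally constant maps $\bbZ_2^{\bbN}\to C$ whose values at $x$ generate $A(x)$.
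\end{proof}

Give $\bbZ_2^{\bbN}$ and $\{\pm1\}^{\bbN}$ their Haar measures.

\begin{proposition}\label{P.generic}
Let $\Phi$ be a smooth invariant. For almost every $x$ there is a conull Borel set $\Sigma\subseteq\{\pm1\}^{\bbN}$ such that $\Sigma=-\Sigma$ and $\Phi(A(x,\sigma))$ is the same for all $\sigma\in\Sigma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L.Borel} the map $x\mapsto\Phi(A(x))$ is Borel. By Proposition~\ref{P.symmetries} (1) it is invariant under translation by the dense subgroup $\bbZ^{\bbN}$ of the compact group $\bbZ_2^{\bbN}$. A Borel set invariant under this subgroup is null or conull, because every nontrivial Fourier coefficient of its indicator function vanishes. So the map is almost everywhere equal to a constant $\Phi_0$.

For each $\sigma$ the map $x\mapsto\sigma x$ preserves the measure. By Fubini's theorem, for almost every $x$ the Borel set
\[
\Sigma_0:=\{\sigma:\Phi(A(\sigma x))=\Phi_0\}
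\]
is conull. Since $A(\sigma x)\cong A(x,\sigma)$, the set $\Sigma:=\Sigma_0\cap(-\Sigma_0)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
The map $A\mapsto\Th(A)$ is Borel by \cite[Proposition~5.1]{FTT}, so the pair $(\Th,\Phi)$ is a smooth invariant. Apply Proposition~\ref{P.generic} to it. Only countably many elements of $\bbZ_2$ are algebraic, so we may choose $x$, and the corresponding set $\Sigma$, with every $x_i$ transcendental.

The set $\Sigma$ has cardinality $2^{\aleph_0}$ and the classes of $=^*$ are countable. Choose $\Sigma_1\subseteq\Sigma$ of cardinality $2^{\aleph_0}$ which meets each class at most once, and consider the algebras $A(x,\sigma)$ for $\sigma\in\Sigma_1$. They are simple and monotracial by Lemma~\ref{L.simple}. Clause (1) and the assertion about $\Phi$ follow from the choice of $\Sigma$ and Proposition~\ref{P.symmetries} (2). Clause (2) is Proposition~\ref{P.symmetries} (3). Clause (3) follows from Theorem~\ref{T.rigid} and Corollary~\ref{C.opposite}.
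\end{proof}

\begin{corollary}
There is a simple, separable, unital, nuclear \cstar-algebra $A$ with the following property. Among the simple, separable, unital, nuclear \cstar-algebras with the same theory, Elliott invariant and Cuntz semigroup as $A$, stable isomorphism is not classified by any smooth invariant.
\end{corollary}

\begin{proof}
Take $x$ and $\Sigma$ as in the last proof, and let $A:=A(x,\sigma)$ for some $\sigma\in\Sigma$. By Theorem~\ref{T.rigid} and Lemma~\ref{L.Borel}, such an invariant would give a Borel map on $\Sigma$ whose fibres are the classes of $=^*$ restricted to $\Sigma$. By Kolmogorov's zero--one law this map is almost everywhere constant. This is impossible, since its fibres are countable.
\end{proof}

\section{Questions}

Our proof depends on nontrivial $K_1$, and on a summand $\theta$ of multiplicity one in \eqref{Eq.F} which is never absorbed. It leaves the following open.

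\begin{question}
Can the algebras in Theorem~\ref{T.main} be chosen to have stable rank one? Can they be chosen to have trivial $K_1$?
\end{question}

\begin{question}
Can isomorphism of simple, separable, unital, nuclear \cstar-algebras with a fixed theory, Elliott invariant and Cuntz semigroup be a complete orbit equivalence relation?
\end{question}

\end{document}
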